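\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\fb}{\mathfrak b}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Poisson Statistics for Quantized Anosov Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a chaotic system can have Poisson spectral statistics. The examples are the nonlinear Anosov maps of the four-torus that Kelmer used to exhibit scarring with simple spectrum. For almost every smooth, or real analytic, member of this family, the level spacing distribution converges to the exponential law as the inverse Planck constant runs through the powers of a fixed prime (finitely many primes being excluded). We also show that on average the levels do not repel for any small Planck constant, and that passing to a subsequence cannot be avoided.
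\end{abstract}

\maketitle

\section{Introduction}
A central question in quantum chaos is how the dynamics of a classical system shows in its quantum spectrum, on the scale of the mean level spacing. Berry and Tabor \cite{BT} conjectured that the levels of a generic integrable system behave like the points of a Poisson process. For chaotic systems, Bohigas, Giannoni and Schmit \cite{BGS} conjectured that they behave like the eigenvalues of a large random matrix, and in particular that they repel each other. Recent progress on the chaotic side \cite{Moy,Naud,Rud} concerns smoothed statistics in random ensembles rather than the spacings between consecutive levels.

It has long been believed that some chaotic systems follow the Poisson law instead. For arithmetic hyperbolic surfaces this was observed numerically in \cite{BGGS,BSS}, and Luo and Sarnak \cite{LS} proved that the number variance over long intervals is too large for random matrix theory. The quantized cat map is also exceptional, but its spectrum is highly degenerate \cite{HB,Kea}. Nonlinear perturbations of the cat map are observed to restore the random matrix behavior \cite{BO}, except that hidden symmetries may split the spectrum into finitely many such sequences \cite{KM}. As far as we know, the Poisson law has not been proved for any chaotic system.

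In this note we prove it for a family of nonlinear Anosov maps, introduced in \cite{Kel1} and studied in \cite{Kel2}. Fix a hyperbolic matrix $B\in\GL(2,\Z)$ and put $D=(\tr B)^2-4\det B$. For a real valued $g\in C^\infty(\T^2)$ let
\[\Phi_g(p,q)=\big(B^tp+\nabla g(B^{-1}q),\,B^{-1}q\big),\qquad (p,q)\in\T^4.\]
The quantization $U_N(\Phi_g)$ is a unitary operator on a space of dimension $N^2$. Write its eigenvalues as $e(\theta_i)$, where $e(x)=e^{2\pi ix}$ and the eigenphases $\theta_i$ lie in $\R/\Z$. For a finite union $J$ of bounded intervals and for $\alpha\in\R/\Z$ let
\[\cN_N(\alpha,J)=\#\{i:\ \theta_i\in\alpha+N^{-2}J\}.\]
Let $s_1,\dots,s_{N^2}$ be the distances between consecutive eigenphases, multiplied by $N^2$, and let $F_N(s)$ be the proportion of the $s_i$ that are at most $s$.

We choose $g$ at random, in the form
\begin{equation}\label{e:g}
g(q)=g_0(q)+\sum_{k}\big(a_k\cos 2\pi k\cdot q+b_k\sin 2\pi k\cdot q\big).
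\end{equation}
Here $g_0\in C^\infty(\T^2)$ is arbitrary and $k$ runs over the nonzero vectors of $\Z^2$ up to sign. The coefficients are independent random variables with densities, such that the series converges in $C^\infty$ almost surely. For example, they can be uniform in $[-\epsilon e^{-|k|},\epsilon e^{-|k|}]$, and then the perturbation is small and real analytic.

\begin{thm}\label{t:main}
For almost every $g$ as in \eqref{e:g}, the operator $U_N(\Phi_g)$ has a simple spectrum for all $N$, and the following holds for every prime $\ell\nmid 2D$. As $N\to\infty$ through the powers of $\ell$,
\[\meas\{\alpha:\ \cN_N(\alpha,J)=m\}\to e^{-|J|}\frac{|J|^m}{m!}\quad\text{for all $J$ and all $m\geq0$},\]
and $F_N(s)\to1-e^{-s}$ for all $s>0$.
\end{thm}

The failure of the random matrix prediction is not confined to prime powers.

\begin{thm}\label{t:all}
There are $c>0$ and $N_0$, depending only on $B$, such that for every centered Gaussian random function $g\in C^\infty(\T^2)$,
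\[\E F_N(s)\geq cs\qquad\text{for all $N\geq N_0$ and $0<s\leq1$}.\]
\end{thm}

For each of the three circular ensembles the limiting spacing distribution function is $O(s^2)$ as $s\to0$ \cite{Meh}. So there is no sequence of $N$ along which $F_N$ converges to one of these laws, either almost surely or in the mean. On the other hand, the Poisson law does not hold along all integers.

\begin{thm}\label{t:cluster}
There is a sequence of integers $N\to\infty$, depending only on $B$, along which $F_N(N^{-A})\to1$ for every $g\in C^\infty(\T^2)$ and every $A>0$.
\end{thm}

The starting point is the idea of \cite{Kel2}. The eigenphases are given by averages of $g$ over periodic orbits of $B$, and these averages can be moved separately because $g$ ranges over an infinite dimensional space. In \cite{Kel2} this is used to make the eigenphases distinct. We make it quantitative, and show that they become independent on the scale of the mean spacing. The use of a random function to produce Poisson statistics goes back to Sinai \cite{Sin} and Major \cite{Maj}, who counted lattice points near a rough random curve. The difficulty here is that $g$ is smooth while the orbits are long and equidistributed, so their averages are all close to each other. We separate them by an $\ell$-adic stationary phase formula. Such formulas go back to Sali\'e \cite{Sal}, and were used for cat maps in \cite{Kel3}.

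\begin{rem}
The maps $\Phi_g$ all preserve a Lagrangian fibration, so they are not generic among Anosov maps. Our results do not address the conjecture of \cite{BGS} for generic systems. The propagator has an invariant subspace for each periodic orbit of $B$, and Theorem \ref{t:main} confirms in this case the heuristic that a superposition of many unrelated spectra is Poisson \cite{BR}. Restricting to one of these subspaces does not restore random matrix statistics, since the eigenphases there are equally spaced. We do not know the limiting statistics when $N$ runs through the primes.
\end{rem}

\section{Background}
\subsection{Classical dynamics}
The map $\Phi_g$ is symplectic, and its derivative is block triangular with diagonal blocks $B^t$ and $B^{-1}$. If we rescale the $p$ component of tangent vectors by a small constant, the derivative becomes uniformly close to the hyperbolic matrix with these two blocks. By the cone criterion, $\Phi_g$ is therefore Anosov for every $g$, small or not.

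Since $B$ is hyperbolic, its eigenvalues are real and irrational. Put $Y=2B-(\tr B)I$, so that $\tr Y=0$, $Y^2=DI$ and $\det Y=-D$. The difference between a matrix $aI+uB$ and its adjugate is $uY$. Applying this to $B^{2m}$, which has determinant one, we get integers $u_m$ with
\begin{equation}\label{e:um}
B^{2m}-B^{-2m}=u_mY,\qquad B^{4m}=I+u_mB^{2m}Y.
\end{equation}
Comparing eigenvalues shows that $|u_m|$ grows exponentially with $m$.

\subsection{Quantum dynamics}
We use the quantization of \cite{Kel1,Kel2}. The inverse Planck constant is the integer $N$, states are functions on $(\Z/N\Z)^2$, and
\[U_N(\Phi_g)\psi(Q)=e\big(Ng(Q/N)\big)\psi(BQ).\]
We identify $Q$ with the point $q=Q/N$ of $\T^2$. By an \emph{orbit} we mean an orbit $O$ of $B$ on these $N^2$ points. We write $T_O$ for its length and $\bar f(O)$ for the average of a function $f$ over it, and we set
\[X_O=NT_O\,\bar g(O).\]

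\section{Proof of Theorem \ref{t:main}}
\subsection{Spectrum}
\begin{prop}[\cite{Kel2}]\label{p:spec}
The eigenphases of $U_N(\Phi_g)$, with multiplicity, are the solutions of $T_O\theta\equiv X_O\pmod 1$, as $O$ runs over the orbits.
\end{prop}
\begin{proof}
On functions supported on $O$ the propagator is a weighted cyclic shift, and the product of the weights is $e(X_O)$. Its characteristic polynomial is thus $z^{T_O}-e(X_O)$.
\end{proof}

As in \cite{Kel2}, a multiple eigenvalue forces $\bar g(O)-\bar g(O')\in\Q$ for two different orbits. The uniform measures on $O$ and $O'$ differ in some Fourier coefficient, so this difference is a nonconstant affine function of one of the $a_k,b_k$ when the others are fixed. It is therefore almost surely irrational. There are countably many pairs of orbits, so almost surely the spectrum is simple for all $N$.

\subsection{Averages over orbits}
Fix a prime $\ell\nmid2D$ and let $N=\ell^n$. We write $|\cdot|_\ell$ both for the absolute value on $\Q_\ell$ and for the maximum norm on $\Q_\ell^2$. Let $\chi$ be the character of $\Q_\ell$ with kernel $\Z_\ell$ and $\chi(a/\ell^n)=e(a/\ell^n)$. The points $Q/N$ form the group $N^{-1}\Z_\ell^2/\Z_\ell^2$, and if $x$ is a lift of $q$ then $e(k\cdot q)=\chi(k\cdot x)$. Let $H$ be the closure of the group generated by $B$ in $\GL(2,\Z_\ell)$. The uniform measure on the orbit of $q$ is the image of the Haar probability measure of $H$ under $h\mapsto hx$.

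Take an even $\tau>0$ with $B^\tau\equiv I\pmod\ell$. The logarithm of $B^\tau$ is a nonzero traceless element of $\Q_\ell[B]$, hence a multiple of $Y\in\GL(2,\Z_\ell)$. It follows that for some $r\geq1$ the group
\[H_0=\{\exp(tY):\ t\in\fb\},\qquad \fb=\ell^r\Z_\ell,\]
has finite index in $H$. Write $\exp(tY)=\ch(t)I+\sh(t)Y$, where
\[\ch(t)=\sum_{j\geq0}\frac{D^jt^{2j}}{(2j)!},\qquad \sh(t)=\sum_{j\geq0}\frac{D^jt^{2j+1}}{(2j+1)!}.\]
Since $\ell$ is odd, these series give for $t,t'\in\fb$
\begin{equation}\label{e:lip}
|\sh(t)-\sh(t')|_\ell=|t-t'|_\ell,\qquad |\ch(t)-\ch(t')|_\ell\leq\ell^{-r}|t-t'|_\ell.
\end{equation}
We will use the fact that a map on a ball of $\Q_\ell$ that multiplies all distances by the same factor is a bijection onto a ball, and carries uniform measure to uniform measure. We also need the evaluation of the quadratic Gauss sum: for $|v|_\ell\geq\ell^{2r}$,
\[\int_\fb\chi(2Dv\sigma^2)\,d\sigma=\gamma(v)|v|_\ell^{-1/2},\qquad|\gamma(v)|=1.\]
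Elements of $1+\ell\Z_\ell$ are squares of units, so $\gamma(uv)=\gamma(v)$ for $u\in1+\ell\Z_\ell$.

For a primitive vector $k\in\Z^2$ consider the line
\[L_k=\{y\in\Q_\ell^2:\ k\cdot Yy=0\}.\]
As $B$ has no rational eigenvector, the linear forms $k\cdot y$ and $k\cdot Yy$ are independent. So there is $\delta_k>0$ with
\begin{equation}\label{e:delta}
\max\big(|k\cdot y|_\ell,\,|k\cdot Yy|_\ell\big)\geq\delta_k|y|_\ell\qquad(y\in\Q_\ell^2).
\end{equation}
If $0\neq y\in L_k$ then $k\cdot y\neq0$, and $Yy$ spans the line orthogonal to $k$. In particular $y$ and $Yy$ are independent. Elements of $H$ commute with $Y$ and have determinant $\pm1$, so
\begin{equation}\label{e:scalar}
0\neq y\in L_k,\quad h\in H,\quad hy\in L_k\quad\Longrightarrow\quad h=wI\ \text{ with }w^4=1.
\end{equation}
For $x\neq0$ we define the set of \emph{critical values}
\[V_k(x)=\{k\cdot y:\ y\in Hx\cap L_k\}.\]
By \eqref{e:scalar} it has at most four elements, whose ratios are fourth roots of unity.

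\begin{lem}\label{l:phase}
Let $\kappa=\ell^r/[H:H_0]$. If $\delta_k|x|_\ell\geq\ell^{2r}$ and $j\equiv1\pmod\ell$, then
\[\int_H\chi(jk\cdot hx)\,dh=\kappa\sum_{v\in V_k(x)}\gamma(v)|v|_\ell^{-1/2}\chi(jv).\]
\end{lem}
\begin{proof}
We integrate over each coset $H_0h$ separately. Put $y=hx$, $a=k\cdot y$ and $b=k\cdot Yy$, so that $\max(|a|_\ell,|b|_\ell)\geq\ell^{2r}$ by \eqref{e:delta}. The coset contributes $\kappa\int_\fb\chi(j\varphi(t))\,dt$, where
\[\varphi(t)=a\ch(t)+b\sh(t),\qquad \varphi'(t)=b\ch(t)+Da\sh(t)=k\cdot Y\exp(tY)y.\]

Suppose that $|b|_\ell>\ell^{-r}|a|_\ell$. By \eqref{e:lip}, $\varphi'$ does not vanish on $\fb$, and $\varphi$ multiplies distances by $|b|_\ell$. Thus $j\varphi$ is uniformly distributed on a ball of radius $\ell^{-r}|b|_\ell>1$, and the integral is zero.

Suppose that $|b|_\ell\leq\ell^{-r}|a|_\ell$. Then $\varphi'$ multiplies distances by $|a|_\ell$, so it maps $\fb$ bijectively onto $b+a\fb$, which contains $0$. Hence $H_0y$ meets $L_k$ exactly once. Changing the representative $h$, we may assume that $b=0$, and then $a=v$ is a critical value. Now $\ch(t)=1+2D\sh(t/2)^2$, and $t\mapsto\sh(t/2)$ is a measure preserving bijection of $\fb$. The integral therefore equals $\chi(jv)\gamma(v)|v|_\ell^{-1/2}$.

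By \eqref{e:scalar}, different cosets give different points of $L_k$, and hence different critical values.
\end{proof}

\subsection{Separated orbits}
We next choose finitely many frequencies that detect most of the orbits. For an integer $\nu\geq1$ let
\[E=\{x\in\Z_\ell^2:\ |\det(x,Yx)|_\ell\geq\ell^{-\nu}\}.\]
This is a compact $H$-invariant union of cosets of $\ell^{\nu+1}\Z_\ell^2$, and it does not contain $0$. Its measure $\mu$ tends to $1$ as $\nu\to\infty$.

If $x$ and $Yx$ are independent, the map $(u,t)\mapsto u\exp(tY)x$ is open near $(1,0)$. This has two consequences. First, each set $HL_k\setminus\{0\}$ is open. Second, for $x\in E$ the cone over $Hx$ contains a nonzero rational vector, and every such vector lies on some $L_k$. By compactness, there is a finite set $\cK$ of primitive vectors such that for every $x\in E$ at least one of the sets $V_k(x)$, $k\in\cK$, is not empty.

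Until the last step of the proof $\nu$ is fixed and $N$ is large. Implied constants may depend on $B,\ell,\nu$, and on the parameters $m$ and $J$ below. Let $\Omega$ be the set of orbits contained in $N^{-1}E/\Z_\ell^2$. Together they have $\mu N^2$ points. For each $O\in\Omega$ fix a lift $x_O\in N^{-1}E$ of one of its points, and put $V_k(O)=V_k(x_O)$. We have $|x_O|_\ell\asymp N$, and $|\exp(tY)x-x|_\ell=|t|_\ell|x|_\ell$ by \eqref{e:lip}. Together with \eqref{e:delta} this gives
\begin{equation}\label{e:sizes}
T_O\asymp N,\qquad\#\Omega\ll N,\qquad N\ll|v|_\ell\leq N\quad(k\in\cK,\ v\in V_k(O)).
\end{equation}

\begin{lem}\label{l:determine}
Let $k\in\cK$, $v\in V_k(O)$ and $v'\in V_k(O')$. If $v'-v\in\Z_\ell$ then $O=O'$.
\end{lem}
\begin{proof}
Let $y,y'\in L_k$ be the corresponding points. By \eqref{e:delta} we have $|y'-y|_\ell\ll1$. As $k$ is primitive, there is $z\in\Z_\ell^2$ with $k\cdot z=v'-v$. The vector $y'-y-z$ is orthogonal to $k$, so it equals $tYy$ with $|t|_\ell\ll N^{-1}$. For large $N$ we have $t\in\fb$, and $\exp(tY)y-y-tYy$ has norm $O(N^{-1})$. Hence $\exp(tY)y\equiv y'\pmod{\Z_\ell^2}$.
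\end{proof}

For $v\in V_k(O)$ we call the $N$-th root of unity $\chi(\ell v)$ a \emph{$k$-node} of $O$. Set
\[\eta=n^{-2}.\]
A set $S\subseteq\Omega$ is \emph{separated} if for every $k\in\cK$ the $k$-nodes of its members, listed with multiplicity, are at mutual distance at least $\eta$ in the complex plane. Let $\Omega'$ consist of the orbits $O$ for which $\{O\}$ is separated. Two different orbits of $\Omega'$ are \emph{neighbors} if they do not form a separated set. Thus a subset of $\Omega'$ is separated exactly when it contains no pair of neighbors.

\begin{lem}\label{l:few}
We have $\#(\Omega\setminus\Omega')\ll\eta N$, and every orbit in $\Omega'$ has $O(\eta N)$ neighbors.
\end{lem}
\begin{proof}
There are $O(\eta N)$ classes $v\in N^{-1}\Z_\ell/\Z_\ell$ for which $\chi(\ell v)$ is within $\eta$ of a given point. For each $k$, Lemma \ref{l:determine} shows that a class comes from at most one orbit. This bounds the number of neighbors. If $O\notin\Omega'$, it has a critical value $v$ with $|\chi(\ell(w-1)v)-1|<\eta$, where $w^4=1$ and $w\neq1$. Since $\ell$ is odd, $w-1$ is a unit, and the same count applies.
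\end{proof}

\subsection{Independence}
Let $\cP_R$ be the real span of the functions $\cos2\pi k\cdot q$ and $\sin2\pi k\cdot q$ with $0<|k|\leq R$, equipped with the $L^2$ inner product.

\begin{prop}\label{p:indep}
For every $m$ there is an $R$ with the following property. Let $g=g_1+G$, where $g_1$ is any fixed function and $G$ is a standard Gaussian vector in $\cP_R$. If $S$ and $S'$ are separated sets with at most $m$ elements each, then the vector $(X_O\bmod1)_{O\in S\cup S'}$ has a density equal to $1+O(N^{-1})$ everywhere.
\end{prop}
\begin{proof}
Fix an orbit $O\in S\cup S'$, say $O\in S$. We will find $f\in\cP_R$ such that
\begin{equation}\label{e:f}
\|f\|\ll1,\qquad|\bar f(O)|\gg\eta^{8m}N^{-3/2},\qquad\bar f(O')=0\quad\text{for all other }O'\in S\cup S'.
\end{equation}

Choose $k\in\cK$ and $v\in V_k(O)$, and let $\omega=\chi(\ell v)$. The members of $S\cup S'$ have at most $8m$ $k$-nodes. Let $P$ be the monic polynomial with a simple zero at each of these nodes that is different from $\omega$. The other nodes of $S$ are at distance at least $\eta$ from $\omega$, and at most one node of $S'$ is at distance less than $\eta/2$. Different $N$-th roots of unity are at distance at least $4/N$. Hence
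\[|P(\omega)|\gg\eta^{8m}N^{-1}.\]
Consider the trigonometric polynomial
\[\Psi(q)=e(k\cdot q)\,P\big(e(\ell k\cdot q)\big).\]
Its coefficients are bounded, and its frequencies are $jk$ with $j\equiv1\pmod\ell$ and $1\leq j\leq1+8m\ell$. We take $R$ large enough to include them for all $k\in\cK$. By Lemma \ref{l:phase}, for every $O'\in\Omega$,
\[\bar\Psi(O')=\kappa\sum_{v'\in V_k(O')}\gamma(v')|v'|_\ell^{-1/2}\chi(v')P(\chi(\ell v')).\]
For $O'=O$ only the term $v'=v$ survives, so $|\bar\Psi(O)|\gg\eta^{8m}N^{-3/2}$ by \eqref{e:sizes}. For the other members of $S\cup S'$ the sum vanishes, with at most one exception. This is an orbit $O'\in S'$ having exactly one critical value $v'$ with $\chi(\ell v')=\omega$.

If there is no exception, take $f=\operatorname{Re}(\zeta\Psi)$, where $|\zeta|=1$ and $\zeta\bar\Psi(O)$ is real. If there is one, then $v'-v$ lies in $\ell^{-1}\Z_\ell$, and by Lemma \ref{l:determine} it does not lie in $\Z_\ell$. By \eqref{e:sizes} we have $v'/v\in1+\ell\Z_\ell$, and therefore
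\[\bar\Psi(O')=e(a/\ell)\bar\Psi(O)\qquad\text{with }\ell\nmid a.\]
Take $f=\operatorname{Re}(\zeta\Psi)$, where now $|\zeta|=1$ and $\zeta\bar\Psi(O')$ is purely imaginary. Since $\ell$ is odd,
\[|\bar f(O)|=|\bar\Psi(O)|\,|\sin(2\pi a/\ell)|\geq|\bar\Psi(O)|\sin(\pi/\ell).\]
This proves \eqref{e:f}.

Condition on the component of $G$ orthogonal to $f$. This determines $X_{O'}$ for all the other $O'\in S\cup S'$. The variable $X_O$ remains Gaussian, with standard deviation
\[\sigma=NT_O|\bar f(O)|/\|f\|\gg\eta^{8m}N^{1/2},\]
which exceeds $N^{1/4}$ for large $N$. By Poisson summation, its density modulo one is $1+O(e^{-\sigma^2})$. So the conditional density of $X_O\bmod1$, given any subset of the other variables, is $1+O(N^{-1})$. Multiplying the successive conditional densities gives the result.
\end{proof}

\subsection{Spacings}
Fix $J$, and put $\lambda=\mu|J|$. We say that $O$ \emph{hits} $\alpha$ if one of its eigenphases lies in $\alpha+N^{-2}J$. By Proposition \ref{p:spec} this means that
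\[X_O\in T_O\alpha+T_ON^{-2}J\pmod1.\]
For $O\in\Omega$ and large $N$, the set on the right has measure $w_O=|J|T_O/N^2\ll N^{-1}$. By Lemma \ref{l:few} we have $\sum_{O\in\Omega'}w_O=\lambda+O(\eta)$, and more generally
\begin{equation}\label{e:Sigma}
\Sigma_m:=\sum_{\substack{S\text{ separated}\\ \#S=m}}\ \prod_{O\in S}w_O=\frac{\lambda^m}{m!}+O(\eta).
\end{equation}
Proposition \ref{p:indep} does not control three orbits with nearby nodes, so we remove such clusters before taking moments. Let $\cN^*(\alpha)$ be the number of orbits in $\Omega'$ that hit $\alpha$ while none of their neighbors does.

\begin{lem}\label{l:moments}
For every $m\geq1$ and almost every $g$ as in \eqref{e:g},
\[\int_0^1\binom{\cN^*(\alpha)}{m}\,d\alpha\to\frac{\lambda^m}{m!}\qquad(n\to\infty).\]
\end{lem}
\begin{proof}
Take $R$ from Proposition \ref{p:indep} and condition on the coefficients in \eqref{e:g} with $|k|>R$. The law of the remaining ones is absolutely continuous with respect to the Gaussian measure on $\cP_R$. It is therefore enough to prove the lemma for $g=g_1+G$.

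Let $Z(\alpha)$ be the number of separated sets $S$ of size $m$ all of whose members hit $\alpha$. Let $W(\alpha)$ be the number of pairs $(S,O')$, where $S$ is such a set and $O'$ is a neighbor of one of its members that also hits $\alpha$. Then
\[Z(\alpha)-W(\alpha)\leq\binom{\cN^*(\alpha)}{m}\leq Z(\alpha).\]
Write $\bar Z$ and $\bar W$ for the integrals over $\alpha$.

By Lemma \ref{l:few} there are $O(\eta N^{m+1})$ candidates for the pair $(S,O')$. Proposition \ref{p:indep}, with $S'=\{O'\}$, shows that each is counted with probability $O(N^{-m-1})$. Thus $\E\bar W\ll n^{-2}$. This is summable in $n$, so $\bar W\to0$ almost surely.

The same proposition gives $\E\bar Z=\Sigma_m+O(N^{-1})$. The second moment $\E\bar Z^2$ is the sum, over pairs of separated sets $S,S'$ of size $m$, of the probability that all members of $S$ hit $\alpha$ and all members of $S'$ hit $\alpha'$, integrated over $\alpha$ and $\alpha'$. The disjoint pairs contribute at most $\Sigma_m^2+O(N^{-1})$. Suppose that $S$ and $S'$ have an orbit $O$ in common, and let $u=\#(S\cup S')$. The probability vanishes unless $T_O(\alpha-\alpha')$ is within $O(N^{-1})$ of an integer, which confines $(\alpha,\alpha')$ to a set of measure $O(N^{-1})$. On that set the probability is $O(N^{-u})$. For each $u$ there are $O(N^u)$ such pairs, so together they contribute $O(N^{-1})$.

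Hence $\bar Z$ has variance $O(\ell^{-n})$. By \eqref{e:Sigma} and the Borel--Cantelli lemma, $\bar Z\to\lambda^m/m!$ almost surely.
\end{proof}

We can now conclude. For almost every $g$, Lemma \ref{l:moments} holds simultaneously for all $\ell,\nu,m$ and all $J$ with rational endpoints. Fix such a $g$. By the method of moments, the distribution of $\cN^*(\alpha)$ for uniform $\alpha$ converges to the Poisson distribution of mean $\mu|J|$. We also have $\cN_N(\alpha,J)\geq\cN^*(\alpha)$ and $\int_0^1\cN_N(\alpha,J)\,d\alpha=|J|$. The case $m=1$ of the lemma then gives
\[\meas\{\alpha:\ \cN_N(\alpha,J)\neq\cN^*(\alpha)\}\leq(1-\mu)|J|+o(1).\]
Letting $n\to\infty$ and then $\nu\to\infty$ proves the first limit in Theorem \ref{t:main} when $J$ has rational endpoints. The general case follows, because replacing $J$ by $J'$ changes $\cN_N(\alpha,J)$ on a set of measure at most $|J\triangle J'|$.

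Finally,
\[\meas\{\alpha:\ \cN_N(\alpha,[0,s])=0\}=N^{-2}\sum_i\max(s_i-s,0).\]
This is a convex function of $s$ with right derivative $F_N(s)-1$, and it converges to $e^{-s}$. When convex functions converge to a differentiable limit, their derivatives converge as well. Hence $F_N(s)\to1-e^{-s}$. \qed

\section{Proof of Theorems \ref{t:all} and \ref{t:cluster}}
\subsection{Level crossings}
Eigenphases from different orbits are linear in $g$, so they cross when $g$ varies. The next lemma turns this into a lower bound for the number of small spacings.

\begin{lem}\label{l:cross}
Let $(X_1,\dots,X_M)$ be any centered Gaussian vector, with $M\geq8$, and let $0<\epsilon\leq1$. The expected number of indices $i$ such that $\dist(X_i-X_j,\Z)\leq2\epsilon/M$ for some $j\neq i$ is at least $\frac{\epsilon}{9}\big(\frac M2-C\sqrt M\big)$, where $C$ is an absolute constant.
\end{lem}
\begin{proof}
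Put $\delta=2/M$, and let $\pi_i(\rho)$ be the probability that $\dist(X_i-X_j,\Z)\leq\rho$ for some $j\neq i$. At most $M/2$ of the points $X_i\bmod1$ can be farther than $\delta$ from all the others, so $\sum_i\pi_i(\delta)\geq M/2$. It suffices to show that
\begin{equation}\label{e:vitali}
\pi_i(\epsilon\delta)\geq\tfrac\epsilon9\big(\pi_i(\delta)-O(M^{-1/2})\big).
\end{equation}

Let $X'$ be an independent copy of $X$. The vector $X(t)=X\cos t+X'\sin t$ has the same law as $X$ for every $t$. Fix $i$ and write $X_i(t)-X_j(t)=R_j\cos(t-t_j)$ with $R_j\geq0$. Let $A(\rho)$ be the set of $t\in\R/2\pi\Z$ for which one of these differences is within $\rho$ of an integer, so that $\E|A(\rho)|=2\pi\,\pi_i(\rho)$. The set $A(\delta)$ is a finite union of arcs
\[I=\{t:\ t-t_j\in\pm[0,\pi],\ |R_j\cos(t-t_j)-a|\leq\delta\},\qquad j\neq i,\ a\in\Z.\]
Let $I'\subseteq I$ be defined in the same way with $\epsilon\delta$ in place of $\delta$. Call $I$ regular if $a=0$ or $R_j\geq|a|+2\delta$. For a regular arc we have $|I'|\geq\epsilon|I|/3$. For $a=0$ this follows from $x\leq\arcsin x\leq\pi x/2$ on $[0,1]$. For $a\neq0$ it holds because the speed $(R_j^2-y^2)^{1/2}$ varies by a factor of at most $\sqrt6$ on $|y-a|\leq\delta$. By the Vitali covering lemma, some disjoint family of regular arcs has at least a third of the measure of their union. Thus $|A(\epsilon\delta)|$ is at least $\epsilon/9$ times the measure of that union.

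A nonempty irregular arc occurs only if $R_j$ is within $2\delta$ of a positive integer. On such an arc $|\cos(t-t_j)|\geq1-6\delta$, so for each $j$ these arcs cover a set of measure $O(\delta^{1/2})$. The variable $R_j$ either vanishes or has a Rayleigh density, which is unimodal and bounded by $1/x$ at the point $x$. So it is within $2\delta$ of a positive integer with probability $O(\delta)$, whatever its variance. The expected measure covered by irregular arcs is therefore $O(M\delta^{3/2})=O(M^{-1/2})$. Taking expectations gives \eqref{e:vitali}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:all}]
We first find many orbits of the same length. Let $T_0$ be the order of $B$ modulo $N$. An element of $\mathrm{SL}(2,\Z/\ell\Z)$ has order at most $2\ell$, and each further power of the prime $\ell$ in the modulus multiplies the order by at most $\ell$. Applying this to $B^2$ gives $T_0\leq2^{\omega(N)+1}N=N^{1+o(1)}$, where $\omega(N)$ is the number of primes dividing $N$.

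More than half of the elements $Q$ of $(\Z/N\Z)^2$ have additive order $N$, since $\prod_\ell(1-\ell^{-2})>1/2$. Let $t$ be the period of such a point. By \eqref{e:um} we have $u_tYQ=0$, hence $N\mid u_tD$, and hence $B^{4t}\equiv I$ modulo $N/\gcd(N,D)$. At most $D^4$ matrices modulo $N$ satisfy this congruence, so $T_0\leq4D^4t$. As $t$ divides $T_0$, it takes at most $4D^4$ values. It follows that there are $M$ orbits of a common length $T$, with
\[MT\geq c_1N^2,\qquad c_1=(8D^4)^{-1},\qquad M\geq N^{1-o(1)}.\]

Apply Lemma \ref{l:cross} to the corresponding variables $X_O$, with $\epsilon=c_1s/2$. Then $2\epsilon/M\leq sT/N^2$. So if $O$ is counted in the lemma, each of its $T$ eigenphases is within $s/N^2$ of another eigenphase, and is thus an endpoint of a spacing with $s_i\leq s$. Each spacing has two endpoints, and we obtain
\[\E F_N(s)\geq\frac{T}{2N^2}\cdot\frac\epsilon9\Big(\frac M2-C\sqrt M\Big)\geq\frac{c_1^2}{100}\,s\]
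once $N$ is large in terms of $B$.
\end{proof}

\subsection{Clusters}
For certain $N$ most orbits are unions of long arithmetic progressions, and a smooth function cannot tell them apart.

\begin{proof}[Proof of Theorem \ref{t:cluster}]
Let $M=|u_m|$ and $N=M^2$, with $m\to\infty$. By \eqref{e:um} we have $B^{4m}=I+MK$, where $K$ is an integer matrix of determinant $-D$. Hence $B^{4mt}\equiv I+tMK\pmod N$ for all $t$, and every period divides $4mM$. The average of $e(k\cdot q)$ over the orbit of $Q$ is
\[\frac1{4m}\sum_{j=0}^{4m-1}e\Big(\frac{k\cdot B^jQ}N\Big)\,\frac1M\sum_{t=0}^{M-1}e\Big(\frac{t\,k\cdot KB^jQ}M\Big).\]
It vanishes unless $k\cdot KB^jQ\equiv0\pmod M$ for some $j$. A common divisor of the entries of $K^tk$ divides the entries of $Dk$. So for given $j$ and $k\neq0$, this congruence holds for a proportion at most $D|k|/M$ of the points $Q$.

Sum this bound over $j$ and over $0<|k|\leq M^{1/4}$. We find that all these averages vanish, except for a proportion $O(mM^{-1/4})=o(1)$ of the points. For the orbits $O$ of the remaining points, and for every $A$,
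\[|\bar g(O)-\hat g(0)|\leq\sum_{|k|>M^{1/4}}|\hat g(k)|=O(N^{-A-4}).\]
By Proposition \ref{p:spec}, all but $o(N^2)$ eigenphases therefore lie in $4mM$ arcs of length $O(N^{-A-3})$, centered at the points of $N\hat g(0)+(4mM)^{-1}\Z$. Since $4mM=o(N^2)$, all but $o(N^2)$ of the spacings satisfy $s_i=O(N^{-A-1})$.
\end{proof}

\end{document}
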